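\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\Gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fS}{\mathfrak S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\hgt}{ht}

\title[Multiples of an integer in thin subgroups of $\SL_2(\Z)$]{On representations of the multiples of a given integer in thin subgroups of $\SL_2(\Z)$}
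\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G$ be any subgroup of $\SL(2,\Z)$ with critical exponent $\delta>3/4$, let $v_0,w_0$ be primitive vectors, and let $\cS$ be the set of integers $v_0\gamma w_0$ with $\gamma\in\G$. Write $\fE(N)$ for the set of $|n|<N$ that pass every congruence test but are missing from $\cS$. We prove that
$|\fE(N)\cap m\Z|\ll (N/m)^{1/2}N^{2(1-\delta)+\eps}$,
uniformly in $1\le m\le N$. Thus for \emph{every} $m$, almost all admissible multiples of $m$ up to $m^{1+\alpha}$ are represented, where $\alpha\to0$ as $\delta\to1$. The bound also holds for semigroups of non-negative matrices, and there the exponent $1/2$ is best possible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bourgain and Kontorovich \cite{BK10} showed that a linear form on an orbit of a thin subgroup of $\SL(2,\Z)$ takes almost all of the values that congruences allow. Their group is free, finitely generated, without parabolics, and of critical exponent $\delta>0.9999493550$. They bound the number of exceptions up to $N$ by $N^{1-\eps_0}$, for some small $\eps_0>0$. Zhang \cite{Zh16} did the same for groups with parabolics and $\delta>593/594$. The method was carried over to continued fraction semigroups in \cite{BK14}. In that setting Huang \cite{Hu}, building on Frolenkov and Kan \cite{FK}, obtained density one for $\delta>5/6$; Magee, Oh and Winter \cite{MOW} supplied a power saving; and Kan \cite{Ka} obtained a positive proportion for $\delta>0.7748\ldots$.

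These theorems average over all integers up to $N$, and they leave open whether a given sparse set consists entirely of exceptions. Our aim is a local-global theorem inside the progression $m,2m,\dots,Km$, valid for every $m$, with $K$ a small power of $m$ and little more than $\sqrt K$ exceptions.

\subsection{Statement of the Main Theorem}\

Fix a primitive row vector $v_0$ and a primitive column vector $w_0$ in $\Z^2$. For $\G\subset\SL(2,\Z)$ put
\[
\cS=\{v_0\gamma w_0:\gamma\in\G\},\qquad
\delta=\limsup_{T\to\infty}\frac{\log\#\{\gamma\in\G:\|\gamma\|\le T\}}{2\log T},
\]
where $\|\gamma\|^2$ is the sum of the squares of the entries. For a non-elementary finitely generated group, $\delta$ is the Hausdorff dimension of the limit set \cite{Su}. An integer is \emph{admissible} if it lies in $\cS$ modulo every $q\ge1$. Let $\fE(N)$ be the set of admissible $|n|<N$ with $n\notin\cS$.

\begin{thm}\label{thm:main}
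Let $\G$ be any subgroup of $\SL(2,\Z)$ with $\delta>3/4$. Then for every $\eps>0$ and all integers $1\le m\le N$,
\begin{equation}\label{eq:main}
|\fE(N)\cap m\Z|\ll \Big(\frac Nm\Big)^{1/2}N^{2(1-\delta)+\eps}.
\end{equation}
The implied constant depends only on $\G,v_0,w_0$ and $\eps$. The bound persists if we add to $\fE(N)$ the admissible $|n|<N$ having fewer than $|n|^{2\delta-1-\eps}$ representations.

The same holds if $\G\subset\SL(2,\Z)$ is a semigroup of non-negative matrices with $\delta>3/4$, the vectors $v_0,w_0$ are non-negative, and only positive $n$ are counted.
\end{thm}

\begin{cor}\label{cor:main}
Let $\alpha>4(1-\delta)/(4\delta-3)$. There is $\beta>0$ such that, for every $m\ge1$ and $K\ge m^\alpha$, all but $O(K^{1-\beta})$ of the admissible integers among $m,2m,\dots,Km$ lie in $\cS$. Moreover, every admissible $m\ge1$ has a multiple $pm\in\cS$ with $p$ prime and $p\ll m^\alpha$.
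\end{cor}

\begin{rmk}
The case $m=1$ reads $|\fE(N)|\ll N^{5/2-2\delta+\eps}$. For the groups of \cite{BK10} this is $O(N^{0.5002})$. For the same groups one may take $\alpha=0.00021$, and among the first $K=m^{1/100}$ multiples of any $m$ there are $O(K^{0.511})$ exceptions.
\end{rmk}

\begin{rmk}\label{rmk:sharp}
For semigroups the exponent $1/2$ cannot be lowered. Rickards and Stange \cite{RS} study the kernel of a sign character on the non-negative matrices in $\G_1(4)$, a semigroup with $\delta=1$. They show that for $v_0=(1,0)$ and $w_0={}^t(2,3)$, the positive integers missing from $\cS$ are the squares and finitely many others. In this example the left side of \eqref{eq:main} is $\gg(N/m)^{1/2}$ for every square $m\le N/4$.
\end{rmk}

\begin{rmk}
For continued fractions, the problem of finding one represented multiple of a given prime was studied by Moshchevitin and Shkredov \cite{MS}. The recent preprints of Shkredov \cite{Sh} and Zhang \cite{Zh26} prove Zaremba's conjecture itself, for the alphabet $\{1,\dots,A\}$ with $A$ large. By Remark \ref{rmk:sharp}, such a conclusion cannot follow for semigroups from a hypothesis on $\delta$ alone.
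\end{rmk}

\subsection{Methods}\

We take a random word $g$ of norm about $N$, put $d=vgw$ for suitable $v\in v_0\G$ and $w\in\G w_0$, and apply the circle method to the quotient $d/m$. With $K=N/m$, this leads to the sums
\[
S(a/q,t)=m\,\E\Big[\one_{m\mid d}\;e\Big(\frac{ad}{mq}\Big)d^{it}\Big],\qquad e(x)=e^{2\pi ix},
\]
where $q(1+|t|)$ is at most about $\sqrt K$. Cut the word in two, so that $d=xz$ for a row vector $x$ and a column vector $z$. The condition $m\mid d$ confines $x$ to a lattice of index $m$, and two such lattices share no primitive vector. The sum over $x$ therefore splits into about $m$ separate problems at scale $K$. This is the source of the uniformity in $m$.

In each lattice we use a two-dimensional large sieve. It loses a factor where rational points cluster, and we show that the loss is at most the height of a lattice attached to $z$. The letters of $z$ pay for this loss, since a random word rarely reaches a large height. The letters not needed for that purpose give further cancellation through a transfer operator.

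\subsection{Local-global?}\

One would like to know that $\fE(N)$ is bounded for every group with $\delta>1/2$. We do not prove this. Our bound is trivial for $\delta\le3/4$, and it does not go below $N^{1/2}$ when $m=1$. By Remark \ref{rmk:sharp}, passing $N^{1/2}$ requires an argument that distinguishes groups from semigroups.

\subsection{Ingredients}\

Factoring $\gamma$, and extending one factor to a full lattice after Cauchy--Schwarz, is the idea of \cite{BK10,BK14}. The one deep result we use is Selberg's $3/16$ theorem for $\SL(2,\Z)$ itself. We pass from it to $\G$ by standard devices: tensor squares as in \cite{CHH}, thickening as in \cite{EMc}, and lower bounds for dimensions of representations as in \cite{SX,Ga}. Proposition \ref{prop:arch} is a form of the elementary case of the fractal uncertainty principle \cite{DZ}. The estimates for heights are in the spirit of \cite{EMa}.

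\subsection{Organization}\

In \S\ref{sec:words} we choose an alphabet in $\G$ and estimate the distribution of its words. Two bounds for the transfer operator are proved in \S\ref{sec:transfer}. The exponential sum is set up in \S\ref{sec:setup}, and the major arcs are evaluated in \S\ref{sec:major}. Sections \ref{sec:min1} and \ref{sec:min2} treat the minor arcs, and \S\ref{sec:finish} concludes.

\section{Estimates for Words}\label{sec:words}

Throughout, $3/4<\delta\le1$, $\sigma=2\delta-3/2$, and $0<\eta<1/100$ is fixed. Implied constants may depend on $\G,v_0,w_0,\eta$, except that the constant in an exponent $O(\eta)$ is absolute. We write $x\sim X$ for $X\le x<2X$. A vector or matrix is \emph{positive} if all its entries are.

\subsection{The Alphabet}\

The stabilizer of a real line in $\SL(2,\Z)$ has $O(T)$ elements of norm at most $T$. Since $\delta>1/2$, some element of $\G$ moves each of finitely many given lines. In particular, the orbit of a non-zero vector spans $\R^2$.

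We may assume that $\G$ contains a positive matrix $h$. In the semigroup case, only $O(T)$ elements of norm at most $T$ have a zero entry. In the group case, $\G$ contains a hyperbolic element of positive trace. Such an element is conjugate in $\SL(2,\Z)$ to a positive matrix, and we conjugate $\G$ and change $v_0,w_0$ accordingly.

\begin{lem}\label{lem:pos}
\emph{(a)} There is a finite $F\subset\G$ such that, for each $\gamma\in\G$, some element of $F\gamma F$ has all its entries positive and $\asymp\|\gamma\|$.

\emph{(b)} For every $q\ge1$ and $x\in v_0\G$ there is $\gamma\in\G$ with $\gamma\equiv I\pmod q$ and $x\gamma$ positive. Likewise $\gamma w_0$ is positive for some $\gamma\in\G$ with $\gamma\equiv I\pmod q$.
\end{lem}

\begin{proof}
Let $\lambda$ be the top eigenvalue of $h$. Then $\lambda^{-k}h^k\to\ell^*\ell$, where $\ell$ and $\ell^*$ are positive row and column eigenvectors.

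In the group case $\G$ also contains a matrix $h_-$ with negative entries. Indeed, take $b\in\G$ preserving neither eigenline of $h$. Its entries in an eigenbasis satisfy $b_{12}b_{21}\ne0$, and
\[
\ell\, bh^{-k}b^{\pm1}\ell^*=\pm b_{12}b_{21}\lambda^k+O(1).
\]
So $\ell\gamma\ell^*<0$ for some $\gamma\in\G$, and we take $h_-=h^k\gamma h^k$ with $k$ large.

(a) As $\ell\G$ and $\G\ell^*$ span $\R^2$, we have $|\ell f\gamma f'\ell^*|\gg\|\gamma\|$ for some $f,f'$ in a fixed finite set. For a large fixed $k$, the entries of $h^kf\gamma f'h^k$ have one sign and size $\asymp\|\gamma\|$. Multiply by $h_-$ if the sign is negative.

(b) In the semigroup case take a power of $h$. In the group case, the elements $\equiv I\pmod q$ form a subgroup of finite index, to which all of the above applies. Choose $\gamma'$ in it with $x\gamma'\ell^*\ne0$, multiply by a high power of $h$ lying in it, and correct the sign. Columns are treated in the same way.
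\end{proof}

\begin{lem}\label{lem:alpha}
There are $R\ge2$ and a finite set $\cA\subset\G$, with $|\cA|\ge R^{2\delta-\eta}$, such that the following hold for all $j\ge1$.
\begin{enumerate}
\item The entries of a word $g\in\cA^j$ lie in $[R^j,R^{j(1+\eta)}]$, and their ratios are bounded.
\item The cones $g\R_{>0}^2$ of distinct words $g\in\cA^j$ are disjoint, and so are the cones ${}^tg\R_{>0}^2$.
\item Two elements of $\cA$ have multiplicatively independent top eigenvalues.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:pos}(a) and the definition of $\delta$, there are a constant $C$ and arbitrarily large $R$ such that $\G$ has at least $R^{2\delta-\eta/2}$ elements with all entries in $[R,CR]$. Let $\cA$ be a proportion $\gg_C1$ of them whose entry sums differ by less than $R$. Then (1) holds once $R^\eta\ge2C$.

The cones of non-negative matrices in $\SL(2,\Z)$ are Farey intervals, so two that meet are nested. In that case $g'=gk$ with $k$ non-negative, and $k\neq I$ would raise the entry sum by at least $2R$. This gives (2) for $j=1$. For longer words, look at the first letter at which they differ, or the last in the case of the transposes.

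The units of one real quadratic field provide $O(\log R)$ traces up to $2CR$. By the divisor bound, each trace occurs $O(R^{1+\eta})$ times in $\cA$. So for large $R$, two elements of $\cA$ have eigenvalues in different fields, which gives (3).
\end{proof}

\subsection{Blocks}\

Let $N$ be large. We write $A\lesssim B$ for $A\ll N^{O(\eta)}B$, and $A\approx B$ for $A\lesssim B\lesssim A$.

For $1\lesssim Y\lesssim N$, a \emph{block of size $Y$} is a uniformly random word $g\in\cA^j$, where $j\ge0$ and $R^j\approx Y$. Each word then has norm $\approx Y$ and probability $\lesssim Y^{-2\delta}$. If $Y\approx Y_1Y_2$ with $Y_1,Y_2\gtrsim1$, then $g$ is a product of independent blocks of sizes $Y_1$ and $Y_2$.

For an arc $I$ of directions with $|I|\gtrsim Y^{-2}$, we have
\begin{equation}\label{eq:frost}
\PP\big(g\R^2_{\ge0}\text{ meets }I\big)\lesssim|I|^\delta,
\end{equation}
and likewise for ${}^tg$. Indeed, the prefixes of size $|I|^{-1/2}$ have disjoint cones of angle $\approx|I|$, and $\lesssim1$ of these meet $I$.

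For $1\le r\le N$, let $\Omega_r$ be the set of primitive column vectors modulo $r$, so that $|\Omega_r|\asymp r^2$. Let $V_r=L^2(\Omega_r)$, taken with the uniform probability measure. In the rest of this section, $w$ is a fixed positive primitive column vector.

\begin{lem}\label{lem:cell}
Let $T\ge1$, and let $y=gw$ for a block $g$ of size $\gtrsim\sqrt{rT}$. For $u\in\Omega_r$ and an arc $I$ of length $O(1/T)$,
\[
\PP\big(y\bmod r\in(\Z/r)^\times u\ \text{ and }y\text{ points into }I\big)\lesssim(rT)^{-\delta}.
\]
\end{lem}

\begin{proof}
Write $g=g_1g_2g_3$, with $g_1$ of size $\sqrt T$ and $g_3$ of size $\sqrt r$. By \eqref{eq:frost}, the second condition restricts $g_1$ to a set of probability $\lesssim T^{-\delta}$. Given $g_1$ and $g_2$, the first condition fixes $g_3w$ modulo $r$ up to a scalar. The vectors $g_3w$ are distinct, positive, primitive and of length $\lesssim\sqrt r$. Two that are proportional modulo $r$ have determinant at least $r$ in absolute value, so they make an angle $\gtrsim1$. This leaves $\lesssim1$ choices of $g_3$.
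\end{proof}

\subsection{Heights}\

For $u\in\Omega_r$, the row vectors $x\in\Z^2$ with $xu\equiv0\pmod r$ form a lattice $\Lambda_u$ of index $r$. Define
\[
\hgt(u)=\frac{2\sqrt r}{\min\{|x|:0\ne x\in\Lambda_u\}}.
\]
Then $\hgt(u)\ge1$ by Minkowski's theorem. The height is unchanged when $u$ is multiplied by a unit, and $\Lambda_{gu}=\Lambda_ug^{-1}$.

\begin{lem}\label{lem:height}
Let $g$ be a block of size $Y$, let $\hgt(u)=G_1$, and let $G_2\ge1$. Then
\[
\PP\big(\hgt(g^{\pm1}u)\ge G_2\big)\lesssim\Big(\frac{G_1}{G_2Y}\Big)^{\delta}+\frac{Y^{2-2\delta}}{G_2^2}.
\]
The first term may be dropped unless $G_2\lesssim G_1Y$, and the second unless $G_1G_2\lesssim Y$.
\end{lem}

\begin{proof}
For a row vector $x\ne0$ and $\rho>0$, the event $|xg^{\pm1}|\le\rho|x|$ is empty unless $\rho\gtrsim1/Y$. It confines a column of $g$, or a row of $g$ in the case of the minus sign, to an arc of length $\lesssim\rho/Y$. By \eqref{eq:frost}, its probability is $\lesssim(\rho/Y)^\delta$.

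The event in the lemma requires $|xg^{\mp1}|\le2\sqrt r/G_2$ for some $x$ primitive in $\Lambda_u$. The two shortest vectors $\pm x_0$ give $\rho=G_1/G_2$, and hence the first term. Every other such $x$ is independent of $x_0$, so
\[
G_1\sqrt r/2\le|x|\lesssim Y\sqrt r/G_2.
\]
There are $O(s^2)$ of these with $|x|\sim s\sqrt r$, each contributing $\lesssim(sG_2Y)^{-\delta}$. Summing over dyadic $s\lesssim Y/G_2$ gives the second term.
\end{proof}

\begin{lem}\label{lem:cusp}
Let $G\ge1$.

\emph{(a)} If $z=gw$ for a block $g$ of size $\sqrt rL$ with $L\ge1$, then $\PP(\hgt(z)\ge G)\lesssim L^{2-2\delta}G^{-2}$.

\emph{(b)} If $\phi\in V_r$ is supported on heights $\sim G$ and $g$ is a block of size $G$, then $\|\E_g\,\phi\circ g\|^2\lesssim G^{-2\delta}\|\phi\|^2$.

\emph{(c)} The proportion of $u\in\Omega_r$ with $\hgt(u)\ge G$ is $\lesssim G^{-2}$.
\end{lem}

\begin{proof}
(a) Write $z=g_1y$, with $g_1$ of size $L$ and $|y|\approx\sqrt r$. A vector $x\in\Lambda_y$ has either $xy=0$ or $|xy|\ge r$. Since $y$ is primitive, this gives $\hgt(y)\lesssim1$. Apply Lemma \ref{lem:height} to $g_1$. Its first term is present only when $G\lesssim L$, and is then $\lesssim$ the second.

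(b) Restrict the argument $u$ of $\E_g\phi(gu)$ to heights $\sim G'$. By Cauchy--Schwarz, the squared norm of this piece is at most $p_1p_2\|\phi\|^2$, where
\[
p_1=\max_{\hgt(u)\sim G'}\PP(\hgt(gu)\ge G),\qquad p_2=\max_{\hgt(u)\sim G}\PP(\hgt(g^{-1}u)\ge G').
\]
If $G'\lesssim1$, Lemma \ref{lem:height} gives $p_1\lesssim G^{-2\delta}$. Otherwise its second term is absent in both applications, and $p_1p_2\lesssim(G'/G^2)^\delta(1/G')^\delta=G^{-2\delta}$. Now sum over dyadic $G'$.

(c) If $\gcd(x_1,x_2,r)=s$, the proportion of $u$ with $x\in\Lambda_u$ is at most $s/r$. There are $O(r/(sG)^2)$ such $x$ with $0<|x|\le2\sqrt r/G$. Sum over $s\mid r$.
\end{proof}

\section{The Transfer Operator}\label{sec:transfer}

Fix $r\ge1$ and $t\in\R$, and in this section put $T=1+|t|$. We consider functions $\Psi(u,\zeta)$ of $u\in\Omega_r$ and a non-zero column $\zeta\in\R^2_{\ge0}$. They are smooth in $\zeta$ and satisfy $\Psi(u,\lambda\zeta)=\lambda^{it}\Psi(u,\zeta)$ for $\lambda>0$. Set
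\[
\cL\Psi(u,\zeta)=\E_{g\in\cA}\Psi(gu,g\zeta).
\]
For $\xi\in[0,1]$ write $\bar\xi={}^t(\xi,1-\xi)$ and $\Psi(\xi)=\Psi(\cdot,\bar\xi)\in V_r$. Our norm is
\[
\|\Psi\|^2=\int_0^1\big(\|\Psi(\xi)\|^2+T^{-2}\|\Psi'(\xi)\|^2\big)\,d\xi .
\]
On an interval $I$ of length $\gg1/T$, a scalar or vector valued function $\psi$ satisfies
\begin{equation}\label{eq:sob}
\sup_I|\psi|^2\ll T\int_I\big(|\psi|^2+T^{-2}|\psi'|^2\big).
\end{equation}

For a word $g$ put $J_g(\xi)=(1,1)g\bar\xi$, and define $g\xi\in[0,1]$ by $g\bar\xi=J_g(\xi)\,\overline{g\xi}$. The map $\xi\mapsto g\xi$ has derivative $J_g^{-2}$. The function $J_g'/J_g$ and its derivative are bounded uniformly in $g$. With $A_g(\xi)=\Psi(g\xi)\circ g\in V_r$, we have
\begin{equation}\label{eq:L}
\cL^j\Psi=\E_{g\in\cA^j}J_g^{it}A_g,\qquad
(\cL^j\Psi)'=\E_{g\in\cA^j}J_g^{it}\Big(it\frac{J_g'}{J_g}A_g+A_g'\Big).
\end{equation}
We also record that, for positive row vectors $x,x'$,
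\begin{equation}\label{eq:phase}
\frac{d}{d\xi}\log\frac{x\bar\xi}{x'\bar\xi}=\frac{\det(x,x')}{(x\bar\xi)(x'\bar\xi)}.
\end{equation}
All constants in this section are independent of $r$.

\subsection{Large $t$}

\begin{prop}\label{prop:arch}
There is $T_0\ge R^{2/\eta}$ such that, if $|t|\ge T_0$ and $R^{2j}\le T<R^{2j+2}$, then
\[
\|\cL^j\Psi\|^2\le T^{1-2\delta+O(\eta)}\|\Psi\|^2.
\]
\end{prop}

\begin{proof}
The vectors $(1,1)g$, for $g\in\cA^j$, are distinct, positive and primitive. So their directions are $\gg T^{-1-\eta}$ apart. If two of them make an angle $\Delta>0$, then \eqref{eq:phase} and one integration by parts give $\int_0^1(J_g/J_{g'})^{it}d\xi\ll(T\Delta)^{-1}$. By Schur's test,
\[
\int_0^1\Big\|\sum_gJ_g^{it}c_g\Big\|^2d\xi\ll T^{O(\eta)}\sum_g\|c_g\|^2\qquad(c_g\in V_r).
\]
For functions $B_g:[0,1]\to V_r$, write $B_g(\xi)=B_g(0)+\int_0^\xi B_g'$. Minkowski's inequality then gives
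\begin{equation}\label{eq:orth}
\int_0^1\Big\|\sum_gJ_g^{it}B_g\Big\|^2d\xi\ll T^{O(\eta)}\sum_g\Big(\|B_g(0)\|^2+\int_0^1\|B_g'\|^2\Big).
\end{equation}

The intervals $g[0,1]$ have disjoint interiors, and their lengths are $\gg T^{-1-\eta}$ and $\ll T^{-1}$. Enlarged to length $\asymp1/T$, they overlap $O(T^\eta)$ times. By \eqref{eq:sob} and the bound $J_g^{-2}\ll1/T$,
\[
\sum_g\Big(\sup\|A_g\|^2+\int_0^1\|A_g'\|^2\Big)\ll T^{1+\eta}\|\Psi\|^2.
\]
Apply \eqref{eq:orth} to $A_g$ and to $(it/T)(J_g'/J_g)A_g$. The corresponding terms of \eqref{eq:L} contribute
\[
\ll|\cA|^{-2j}T^{1+O(\eta)}\|\Psi\|^2\ll T^{1-2\delta+O(\eta)}\|\Psi\|^2.
\]
The remaining term contributes $\ll T^{-2}\E_g\int\|A_g'\|^2\ll T^{-1+\eta}\|\Psi\|^2$. Taking $T_0$ large absorbs the constants.
\end{proof}

\subsection{Bounded $t$}\

Let $\Delta(r)$ be the kernel of $\SL(2,\Z)\to\SL(2,\Z/r)$. Selberg's theorem \cite{Se} states that the non-zero spectrum of the Laplacian on $\Delta(r)\backslash\mathbb H$ lies in $[3/16,\infty)$. Equip $\Delta(r)\backslash\SL(2,\R)$ with its invariant probability measure. By the decay of spherical functions, right $\mathrm{SO}(2)$-invariant functions $\Theta_1,\Theta_2$ on this space satisfy
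\begin{equation}\label{eq:selberg}
\int\Theta_1(hg)\overline{\Theta_2(h)}\,dh=\int\Theta_1\int\overline{\Theta_2}+O\big(\|g\|^{-1/2}\|\Theta_1\|_2\|\Theta_2\|_2\big),
\end{equation}
with an absolute constant.

\begin{lem}\label{lem:coeff}
Let $\pi$ be an irreducible unitary representation of $\SL(2,\Z/r)$, and let $\phi,\psi$ be unit vectors. Then for $Y\ge1$,
\[
\sum_{\gamma\in\SL(2,\Z),\ \|\gamma\|\le Y}|\langle\pi(\gamma)\phi,\psi\rangle|^2\ll\frac{Y^2}{\dim\pi}+Y^{3/2}.
\]
\end{lem}

\begin{proof}
Let $U=\{g\in\SL(2,\R):\|g\|\le2\}$, and put
\[
\Theta_\phi(g)=\sum_{\gamma\in\SL(2,\Z)}\one_U(\gamma^{-1}g)\;(\pi\otimes\bar\pi)(\gamma)(\phi\otimes\bar\phi).
\]
This is a vector valued function on $\Delta(r)\backslash\SL(2,\R)/\mathrm{SO}(2)$, bounded by an absolute constant. Its mean is an absolute constant times the projection of $\phi\otimes\bar\phi$ to the invariant vectors. By Schur's lemma, that projection has length $(\dim\pi)^{-1/2}$. Apply \eqref{eq:selberg} to the coordinates of $\Theta_\phi$ and $\Theta_\psi$, sum, and unfold. The result is
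\[
\int_U\sum_\gamma\one_U(\gamma^{-1}hg)\,|\langle\pi(\gamma)\phi,\psi\rangle|^2\,dh\ll\frac1{\dim\pi}+\|g\|^{-1/2}.
\]
Integrate over $\|g\|\le4Y$, a set of volume $\asymp Y^2$. All terms on the left are non-negative, and each $\gamma$ with $\|\gamma\|\le Y$ receives the weight $\mathrm{vol}(U)^2$.
\end{proof}

Let $\cU(q)$ be the principal congruence subgroup of level $q$ in $\SL(2,\widehat\Z)$.

\begin{lem}\label{lem:dim}
For each $Y$ there is $q_0$ such that, for all $r$, every representation $\pi$ of $\SL(2,\Z/r)$ of dimension less than $Y$ is trivial on $\cU(q_0)$.
\end{lem}

\begin{proof}
The matrix $n=\sm1101$ is conjugate modulo $r$ to $n^{a^2}$, for every unit $a$. So if $\pi(n)$ has an eigenvalue of order $s$, then $\dim\pi$ is at least the number of squares in $(\Z/s)^\times$. This number tends to infinity with $s$. Hence there is $s_0=s_0(Y)$ such that $\pi$ is trivial on $n^{s_0}$, and likewise on its transpose.

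The closed group generated by these two elements contains $\cU(s_0^2)$. This is checked one prime at a time, and is clear for $p\nmid s_0$. For $p\mid s_0$, factor into lower triangular, diagonal and upper triangular matrices, and note that $\sm1{s_0x}01\sm10{s_0}1$ has upper left entry $1+s_0^2x$.
\end{proof}

Given $q_0$, let $\Pi$ be the orthogonal projection of $V_r$ obtained by averaging over $\cU(q_0)$. It commutes with $\cL$, because $\cU(q_0)$ is normal.

\begin{prop}\label{prop:cong}
There is $q_0$ such that, if $|t|\le2T_0$ and $\Pi\Psi=0$, then for all $j\ge0$,
\[
\|\cL^j\Psi\|^2\ll R^{j(-\sigma+O(\eta))}\|\Psi\|^2.
\]
\end{prop}

\begin{proof}
Let $Y=R^{j_0}$ with $j_0$ large, and take $q_0$ from Lemma \ref{lem:dim}. Every irreducible constituent of $\ker\Pi$ then has dimension at least $Y$. For scalars $|b_g|\le1$, consider the operator $\phi\mapsto\E_{g\in\cA^{j_0}}b_g\,\phi\circ g$ on one constituent. Apply Cauchy--Schwarz to a matrix coefficient, extend the sum to all $\|\gamma\|\le2Y^{1+\eta}$, and use Lemma \ref{lem:coeff}. The squared norm of the operator is
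\[
\ll|\cA|^{-j_0}Y^{3/2+O(\eta)}\le Y^{-\sigma+O(\eta)}.
\]
The same bound therefore holds on all of $\ker\Pi$.

Now insert $\Psi(g\xi)=\Psi(0)+\int_0^1\one_{s<g\xi}\Psi'(s)\,ds$ in \eqref{eq:L}. For fixed $\xi$ and $s$, the terms containing $A_g$ are operators of the above kind applied to $\Psi(0)$ or $\Psi'(s)$. The term containing $A_g'$ has squared norm $\ll Y^{-2}\|\Psi\|^2$. Hence
\[
\|\cL^{j_0}\Psi\|^2\le CY^{-\sigma+O(\eta)}\|\Psi\|^2,
\]
where $C$ depends on $T_0$ but not on $j_0$. Fix $j_0$ with $Y^\eta\ge C$ and iterate. The leftover powers $\cL^j$ with $j<j_0$ are bounded.
\end{proof}

From now on, $T_0$ and $q_0$ are fixed.

\section{Setup of the Exponential Sum and Major/Minor Arcs}\label{sec:setup}

\subsection{The Ensemble}\

Let $\chi$ be smooth and even, with $0\le\chi\le1$, equal to $1$ on $[-T_0,T_0]$ and supported in $[-2T_0,2T_0]$. Write $\chi(t)=\int\kappa(s)e^{its}ds$, where $\kappa$ is a real Schwartz function.

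Fix a class $b_0\bmod q_0$ that meets $\cS$. By Lemma \ref{lem:pos}(b), fix a positive $w\in\G w_0$ with $w\equiv w_0\pmod{q_0}$. Given a positive $v\in v_0\G$ and a block $g$ of size $N$, put
\[
d=vgw,\qquad H_b(s)=\E\big[\one_{d\equiv b\ (q_0)}\,\kappa(s-\log d)\big].
\]
We choose $v$ so as to move the peak of $H_{b_0}$ to $\log N$.

\begin{lem}\label{lem:ensemble}
There is $0<\tau<\log2$ such that, for every large $N$, the length of $g$ and the vector $v$ can be chosen with the following properties. The entries of $v$ are $\approx1$ and have bounded ratio, and
\[
|H_{b_0}(s)|\gg1/\log N\qquad\text{for }|s-\log N|\le\tau.
\]
\end{lem}

\begin{proof}
Let the length of $g$ be the largest $j$ with $R^{j(1+\eta)}\le N^{1-\eta}$. Some class of $g$ modulo $q_0$ has probability at least $q_0^{-3}$, and the image of $\G$ modulo $q_0$ is a group. By Lemma \ref{lem:pos}(b), there is thus a positive $v_1\in v_0\G$, taken from a fixed finite set, with $\PP(v_1gw\equiv b_0)\ge q_0^{-3}$.

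By Lemma \ref{lem:alpha}(3), after passing to powers, $\G$ contains positive $h_1,h_2\equiv I\pmod{q_0}$ with multiplicatively independent top eigenvalues $\lambda_1,\lambda_2$. Let $\ell$ now be a positive row eigenvector of $h_2$. As $k_1,k_2\to\infty$,
\[
v_1h_1^{k_1}h_2^{k_2}=c\,\lambda_1^{k_1}\lambda_2^{k_2}(\ell+o(1))
\]
for some $c>0$. By Kronecker's theorem, for any $\tau>0$ and all sufficiently large $U$, there is therefore a $v\in v_0\G$ with
\begin{equation}\label{eq:v}
v\equiv v_1\pmod{q_0},\qquad v=U(\ell+O(\tau)).
\end{equation}

Let $\nu$ be the law of $\log(\ell gw)$ restricted to the event $v_1gw\equiv b_0$, and put $H=\nu*\kappa$ and $A=\max|H|$. If $\kappa_+$ is the Fej\'er kernel with spectrum in $[-1,1]$, then $\nu*\kappa_+=H*\kappa_+$. So every unit interval has $\nu$-mass $O(A)$. Since $\nu$ has mass $\gg1$ on an interval of length $O(\log N)$, we get $A\gg1/\log N$. By the decay of $\kappa$, the maximum is attained at a point $s_0$ within $O(1)$ of the support of $\nu$.

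Take $U=Ne^{-s_0}$ in \eqref{eq:v}, noting that $N^\eta\ll U\lesssim1$. Then
\[
\log d=\log U+\log(\ell gw)+O(\tau).
\]
The bound for unit intervals gives $H_{b_0}(s)=H(s_0)+O(\tau A)$ when $|s-\log N|\le\tau$. It remains to fix $\tau$ small.
\end{proof}

\subsection{Major/Minor Arcs Decomposition}\

Put $K=N/m$, and assume that $K\ge N^\eta$. Let
\[
\cB=\big\{k\in\Z\cap[K,e^\tau K]:\ mk\equiv b_0\ (q_0),\ \ \PP(d=mk)\le N^{-1-\eta}\big\},
\]
and let $\hat f(\theta)=\sum_{k\in\cB}e(-k\theta)$. Take the Farey dissection of order $\lfloor\sqrt K\rfloor$. Its arcs are $a/q+I_{a/q}$, where the interval $I_{a/q}$ extends a distance $\asymp1/(q\sqrt K)$ to each side of $0$.

Fix a smooth $\omega$, supported in $[1/2,4]$ and equal to $1$ on $[1,2]$. Define $C_{a/q}(t)$ by Mellin inversion:
\begin{equation}\label{eq:C}
\omega(k/K)\int_{I_{a/q}}\hat f(a/q+\beta)e(k\beta)\,d\beta=\int_\R C_{a/q}(t)(mk)^{it}\,dt\qquad(k>0).
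\end{equation}
Below, $\sum_a^*$ runs over the reduced residues modulo $q$. Two applications of Plancherel's theorem give
\begin{equation}\label{eq:planch}
\sum_{q\le\sqrt K}\sideset{}{^*}\sum_a\int|C_{a/q}(t)|^2dt\ll\frac{|\cB|}K.
\end{equation}
Integration by parts gives $C_{a/q}(t)\ll_A|\cB|\,(\sqrt K/(q|t|))^A$ for every $A$. So the range $|t|>N^\eta\sqrt K/q$ is negligible.

Multiply \eqref{eq:C} by $e(ak/q)$ and sum over the arcs. At positive integers $k$, the left side becomes $\one_\cB(k)$. Therefore
\begin{equation}\label{eq:circle}
m\,\PP(d\in m\cB)=\sum_{q\le\sqrt K}\sideset{}{^*}\sum_a\int C_{a/q}(t)S(a/q,t)\,dt,
\end{equation}
where
\[
S(a/q,t)=m\,\E\Big[\one_{m\mid d}\;e\Big(\frac{ad}{mq}\Big)d^{it}\Big].
\]

Let $x$ and $z$ be primitive, with $xz\equiv b\pmod{q_0}$, and let $\gamma$ be Haar random in $\cU(q_0)$. At a prime $p\mid q_0$, the vector $\gamma z$ is uniform on $z+q_0\Z_p^2$. At any other prime it is uniform on the primitive vectors. So the law $\mu_b$ of $x\gamma z\in\widehat\Z$ depends only on $b$. Set
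\begin{align*}
\fS_b(a/q)&=m\int\one_{m\mid n}\;e\Big(\frac{an}{mq}\Big)\,d\mu_b(n),\\
S^\flat(a/q,t)&=\sum_{b\bmod q_0}\fS_b(a/q)\;\E\big[\one_{d\equiv b}\,d^{it}\big].
\end{align*}
We write the right side of \eqref{eq:circle} as $\mathcal M+\mathcal E$, with main term
\[
\mathcal M=\sum_{q\le K^{1/4}}\sideset{}{^*}\sum_a\int C_{a/q}(t)\chi(t)S^\flat(a/q,t)\,dt.
\]

\section{The Major Arcs}\label{sec:major}

\begin{thm}\label{thm:major}
For large $N$, we have $|\mathcal M|\gg|\cB|K^{-1}(\log N)^{-2}$.
\end{thm}

\subsection{The Modular Component}\

Let $c_q$ denote the Ramanujan sum. At a prime $p\nmid q_0$, the density of $\mu_b$ is $p/(p+1)$ on $p\Z_p$ and $p^2/(p^2-1)$ on the units. That is, it equals $1-c_p(n)/(p^2-1)$. The product of all the local densities at $n=mk$ is thus
\[
\mathfrak D_b(k)=q_0\one_{mk\equiv b\ (q_0)}\prod_{p\mid m,\ p\nmid q_0}\frac p{p+1}\ \prod_{p\nmid mq_0}\Big(1-\frac{c_p(k)}{p^2-1}\Big),
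\]
and $\fS_b(a/q)$ is the coefficient of $e(-ak/q)$ in its expansion. The first factor has period $q_0$ in $k$, and the second is a constant at most $1$. Expanding the last product shows that, uniformly in $m$,
\begin{equation}\label{eq:Sb}
\fS_b(a/q)\ll q^{-2},\qquad\sideset{}{^*}\sum_a\fS_b(a/q)e(-ak/q)\ll(q,k)\,q^{-2}.
\end{equation}
By the divisor bound, it follows for $k\asymp K$ that
\begin{equation}\label{eq:sing}
\sum_{q\le K^{1/4}}\sideset{}{^*}\sum_a\fS_b(a/q)e(-ak/q)=\mathfrak D_b(k)+O(K^{-1/5}).
\end{equation}
For $k\in\cB$ we have $\mathfrak D_{b_0}(k)\gg1/\log N$, and $\mathfrak D_b(k)=0$ for the other classes $b$.

\subsection{The Archimedean Component}\

Put $W_b(k)=\omega(k/K)H_b(\log mk)/k$. Since $\int H_b(s)e^{its}ds=\chi(t)\,\E[\one_{d\equiv b}d^{it}]$, formula \eqref{eq:C} gives
\[
\int C_{a/q}(t)\chi(t)\,\E[\one_{d\equiv b}d^{it}]\,dt=\int_{I_{a/q}}\hat f(a/q+\beta)\int_0^\infty W_b(k)e(k\beta)\,dk\,d\beta.
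\]
The function $H_b$ and its derivatives are bounded, so the inner integral is $O((1+K|\beta|)^{-2})$. Extending the range of $\beta$ to $\R$, we find that the right side equals
\begin{equation}\label{eq:arch}
\sum_{k\in\cB}W_b(k)e(-ak/q)+O\big(|\cB|\,qK^{-3/2}\big).
\end{equation}

\subsection{Conclusion}\

By \eqref{eq:Sb}, \eqref{eq:sing} and \eqref{eq:arch},
\[
\mathcal M=\sum_{k\in\cB}\frac{H_{b_0}(\log mk)}k\,\mathfrak D_{b_0}(k)+O\big(|\cB|K^{-6/5}\big).
\]
By Lemma \ref{lem:ensemble} and continuity, the numbers $H_{b_0}(\log mk)$ have one sign and size $\gg1/\log N$. As $K\ge N^\eta$, Theorem \ref{thm:major} follows. \qed

\section{Minor Arcs I: A Large Sieve with Heights}\label{sec:min1}

In this section and the next, $q\sim Q$ and $1+|t|\sim T$, where $Q,T\ge1$ and $QT\ll N^\eta\sqrt K$. Put
\[
r=mq,\qquad X=\sqrt m\,Q^{3/2}T,\qquad L=\max\Big(\frac K{Q^2T},\,T\Big)\approx\frac K{Q^2T}.
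\]
Since $X\sqrt{mQ}\,L\approx N$, we may split $g=g_1g_2$ into blocks of sizes $X$ and $\sqrt{mQ}\,L$. Let $x=vg_1$ and $z=g_2w$, so that $d=xz$. Define
\[
\Phi_{q,t}(u,\zeta)=m\,\E_x\Big[\one_{m\mid xu}\;e\Big(\frac{xu}r\Big)(x\zeta)^{it}\Big]\qquad(u\in\Omega_r).
\]
For $a$ prime to $r$, the definitions give
\begin{equation}\label{eq:SPhi}
S(a/q,t)=\E_z\,\Phi_{q,t}(az,z),\qquad S^\flat(a/q,t)=\E_z\,\Pi\Phi_{q,t}(az,z).
\end{equation}
For dyadic $G\ge1$, let $\Phi^G_{q,t}=\one_{\hgt(u)\sim G}\,\Phi_{q,t}$.

\begin{thm}\label{thm:sieve}
We have
\[
\sum_{q\sim Q}\int_{1+|t|\sim T}\|\Phi^G_{q,t}\|^2\,dt\lesssim G\,mQT\,X^{-2\delta}.
\]
\end{thm}

We treat the sum over $q$ first.

\begin{lem}\label{lem:sieve}
Let $\alpha_x$ be complex numbers supported on the primitive vectors in a square of side $D=\sqrt m\,Q^{3/2}$. Then
\[
\sum_{q\sim Q}\E_{u\in\Omega_{mq}}\one_{\hgt(u)\sim G}\Big|m\sum_x\alpha_x\one_{m\mid xu}\,e\Big(\frac{xu}{mq}\Big)\Big|^2\ll G\,mQ\sum_x|\alpha_x|^2.
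\]
\end{lem}

\begin{proof}
Attach to $u$ the lattice $\Lambda=\{x:m\mid xu\}$, of index $m$, and the point $\psi=u/r\in\R^2/\Lambda^*$, where $\Lambda^*$ is the dual lattice. As a character of $\Lambda$, the point $\psi$ has kernel $\Lambda_u$. So it has order exactly $q$, and $\Lambda_u^*=\Lambda^*+\Z\psi$. A pair $(\Lambda,\psi)$ comes from at most $[\Lambda^*:\Z^2]=m$ vectors $u$. The left side is therefore
\[
\ll\frac m{Q^2}\sum_\Lambda\sum_\psi\Big|\sum_{x\in\Lambda}\alpha_xe(x\psi)\Big|^2,
\]
where $\psi$ runs over the distinct points arising from $q\sim Q$ and $\hgt(u)\sim G$. A primitive $x$ lies in only one of the lattices $\Lambda$, namely $\Z x+m\Z^2$. It thus suffices to show, for each $\Lambda$, that
\begin{equation}\label{eq:ls}
\sum_\psi\Big|\sum_{x\in\Lambda}\alpha_xe(x\psi)\Big|^2\ll GQ^3\sum_{x\in\Lambda}|\alpha_x|^2.
\end{equation}

Pass to the dual inequality, and majorize the square by a non-negative function whose Fourier transform is supported in the disc of radius $1/D$. By Poisson summation over $\Lambda$ and Schur's test, the best constant in \eqref{eq:ls} is $\ll(D^2/m)\mathcal N=Q^3\mathcal N$. Here $\mathcal N$ is the largest number of lifts $\psi'\in\R^2$ of our points lying within $1/D$ of a lift of one such point $\psi$.

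If $\psi'$ has order $q'$, then $q'(\psi-\psi')$ lies in $\Lambda_u^*$ and has length at most $2Q/D\ll r^{-1/2}$. The lattice $\Lambda_u^*$ is a rotation of $r^{-1}\Lambda_u$, so it has $O(\hgt(u))=O(G)$ such vectors. The class of the vector in $\Lambda_u^*/\Lambda^*$ determines $q'$ modulo $q$. This leaves $O(1)$ values of $q'$, each of which determines $\psi'$. Hence $\mathcal N\ll G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sieve}]
The vectors $x$ are positive and primitive, with entries of bounded ratio and $|x|\approx X$. By Lemma \ref{lem:alpha}(2), each has probability $\lesssim X^{-2\delta}$. Split the sum over $x$ into squares of side $D=X/T$. We claim that each square interacts with only $\lesssim1$ others.

If $T\le N^{3\eta}$, there are $\lesssim1$ squares in all. Otherwise majorize the ranges of $t$ and $\xi$ by smooth weights, supported where $|t|\asymp T$ and $x\bar\xi\asymp|x|$. On expanding the norm, a pair $x,x'$ produces an integral with phase $t\log(x\bar\xi/x'\bar\xi)$. Its amplitude has bounded derivatives in $t/T$ and $\xi$. By \eqref{eq:phase} and repeated integration by parts in $\xi$, the integral is $O(N^{-100})$ unless the angle between $x$ and $x'$ is at most $N^\eta/T$. In that case
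\[
\log(x\bar\xi/x'\bar\xi)=\log(|x|/|x'|)+O(N^\eta/T),
\]
and the $t$-integral is negligible unless $\log(|x|/|x'|)\ll N^{2\eta}/T$. So only pairs with $|x-x'|\lesssim X/T$ matter, as claimed.

By Cauchy--Schwarz we may now treat the squares separately. For fixed $t$ and $\xi$, apply Lemma \ref{lem:sieve} to each square. The coefficients $\alpha_x$ are bounded multiples of the probabilities of the vectors $x$, both for $\Phi^G_{q,t}$ and for its normalized derivative. Summing over the squares gives $\lesssim GmQX^{-2\delta}$, and the integration adds a factor $O(T)$.
\end{proof}

\section{Minor Arcs II: The Average over $z$}\label{sec:min2}

We keep the notation of \S\ref{sec:min1}, and write $\E_a$ for the average over $(\Z/r)^\times$. The next estimate recovers the factor $G$ lost in Theorem \ref{thm:sieve}.

\begin{thm}\label{thm:z}
Let $\Psi$ be as in \S\ref{sec:transfer} and supported on $\hgt(u)\sim G$. Suppose that either $|t|\ge T_0$ and $\Psi^\circ=\Psi$, or $|t|\le2T_0$ and $\Psi^\circ=(1-\Pi)\Psi$. Then
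\[
\E_a\big|\E_z\Psi^\circ(az,z)\big|^2\lesssim r^{1-\delta}\,T^{1/2}\,G^{-1}L^{-\sigma}\,\|\Psi\|^2.
\]
\end{thm}

\begin{proof}
Let $y=g'w$ for a block $g'$ of size $\gtrsim\sqrt{rT}$, and cut $[0,1]$ into intervals of length $\asymp1/T$. By Lemma \ref{lem:cell}, the probability that $ay\equiv u$ and that $y$ points into a given interval is $\lesssim r^{-1}(rT)^{-\delta}$. Summing \eqref{eq:sob} over all $u$ and all intervals gives, for any function $\Xi$ as in \S\ref{sec:transfer},
\begin{equation}\label{eq:eval}
\E_a\E_y|\Xi(ay,y)|^2\lesssim(rT)^{1-\delta}\|\Xi\|^2.
\end{equation}
If $y$ is obtained from $z$ by deleting the first $j$ letters, then
\begin{equation}\label{eq:peel}
\E_z\Xi(az,z)=\E_y\,\cL^j\Xi(ay,y).
\end{equation}

\emph{Case 1: $\Psi^\circ=\Psi$ and $G>\sqrt L$.} Use Cauchy--Schwarz, Lemma \ref{lem:cusp}(a), and \eqref{eq:eval} with $y=z$. They give
\[
\E_a|\E_z\Psi(az,z)|^2\lesssim L^{2-2\delta}G^{-2}(rT)^{1-\delta}\|\Psi\|^2.
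\]
This suffices, since $L^{2-2\delta}G^{-1}\le L^{-\sigma}$. The argument is valid for every $t$.

\emph{Case 2: $\Psi^\circ=\Psi$ and $G\le\sqrt L$.} Let $k$ be the largest integer with $T^{(k+1)/2}\le L$. As $L\ge T$, we have $k\ge1$, and so
\[
T^{k+1/2}\ge T^{(k+2)/2}>L.
\]
Delete from $z$ the first $k$ words of the length used in Proposition \ref{prop:arch}. Each has norm $T^{1/2+O(\eta)}$, so the remaining block has size $\gtrsim\sqrt{rT}$. Apply that proposition $k$ times, noting that $T^{kO(\eta)}\lesssim1$. By \eqref{eq:peel} and \eqref{eq:eval}, we obtain the bound $\|\Psi\|^2$ times
\[
(rT)^{1-\delta}T^{k(1-2\delta)}=r^{1-\delta}T^{1/2}\,T^{(k+1/2)(1-2\delta)}\le r^{1-\delta}T^{1/2}L^{1-2\delta}.
\]
Finally, $L^{1-2\delta}=L^{-1/2}L^{-\sigma}\le G^{-1}L^{-\sigma}$.

\emph{Case 3: $\Psi^\circ=(1-\Pi)\Psi$ and $G\le L$.} Here $T\ll1$. Split the word of $z$ into blocks of sizes $G$, $L/G$ and $\sqrt r$, and let $j_1,j_2$ be the lengths of the first two. Write $\Psi^*(u)$ for the Sobolev norm of the scalar function $\xi\mapsto\Psi(u,\bar\xi)$. By \eqref{eq:sob} and \eqref{eq:L},
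\[
(\cL^{j_1}\Psi)^*(u)\ll\E_{g\in\cA^{j_1}}\Psi^*(gu).
\]
Lemma \ref{lem:cusp}(b) therefore gives $\|\cL^{j_1}\Psi\|^2\lesssim G^{-2\delta}\|\Psi\|^2$. By Proposition \ref{prop:cong},
\[
\|\cL^{j_2}(1-\Pi)\cL^{j_1}\Psi\|^2\lesssim(L/G)^{-\sigma}G^{-2\delta}\|\Psi\|^2=G^{-3/2}L^{-\sigma}\|\Psi\|^2.
\]
Since $\Pi$ commutes with $\cL$, we conclude by \eqref{eq:peel} and \eqref{eq:eval}.

\emph{Case 4: $\Psi^\circ=(1-\Pi)\Psi$ and $G>L$.} The term $\Psi$ is covered by Case 1. The group $\cU(q_0)$ has $O(1)$ orbits on $\Omega_r$, all of the same size. So by Cauchy--Schwarz, Lemma \ref{lem:cusp}(c) and \eqref{eq:sob},
\[
|\Pi\Psi(u,\zeta)|^2\ll\big(\E_{u'}|\Psi(u',\zeta)|\big)^2\lesssim G^{-2}\|\Psi\|^2\le G^{-1}L^{-\sigma}\|\Psi\|^2.\qedhere
\]
\end{proof}

\section{Putting It All Together}\label{sec:finish}

\begin{thm}\label{thm:minor}
We have
\[
\sum_{q\le\sqrt K}\sideset{}{^*}\sum_a\int_{|t|\le N^\eta\sqrt K/q}\big|S(a/q,t)-\chi(t)S^\flat(a/q,t)\big|^2dt\lesssim N^{2-2\delta}K^{-1/2}.
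\]
\end{thm}

\begin{proof}
It suffices to treat one dyadic range $q\sim Q$, $1+|t|\sim T$. Write
\[
S-\chi S^\flat=(1-\chi)S+\chi\cdot(S-S^\flat).
\]
The first term is supported on $|t|\ge T_0$, and the second on $|t|\le2T_0$. The sum over $a$ is at most $q$ times the average $\E_a$. Insert \eqref{eq:SPhi}, and decompose $\Phi_{q,t}$ into its $O(\log N)$ pieces $\Phi_{q,t}^G$. By Theorems \ref{thm:z} and \ref{thm:sieve}, each piece contributes
\[
\lesssim Q\cdot(mQ)^{1-\delta}T^{1/2}G^{-1}L^{-\sigma}\cdot GmQT\,(mQ^3T^2)^{-\delta}=m^{2-2\delta}(Q^2TL)^{-\sigma}.
\]
This is at most $m^{2-2\delta}K^{-\sigma}=N^{2-2\delta}K^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:Sb},
\[
\sum_{q>K^{1/4}}\sideset{}{^*}\sum_a\int|\chi S^\flat|^2dt\ll K^{-1/2}.
\]
Together with Cauchy--Schwarz, \eqref{eq:planch} and Theorem \ref{thm:minor}, this gives
\[
|\mathcal E|^2\lesssim\frac{|\cB|}K\,N^{2-2\delta}K^{-1/2}.
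\]
By the definition of $\cB$, the left side of \eqref{eq:circle} is at most $N^{-\eta}|\cB|/K$. So Theorem \ref{thm:major} forces $|\mathcal E|\gtrsim|\cB|/K$. Comparing the two bounds,
\begin{equation}\label{eq:B}
|\cB|\lesssim K^{1/2}N^{2-2\delta}.
\end{equation}

Consider a multiple $n$ of $m$ in $[N,e^\tau N]$, with $n\equiv b_0\pmod{q_0}$ and $n/m\notin\cB$. Each word has probability $\lesssim N^{-2\delta}$, and distinct words give distinct elements of $\G$. Hence $n$ has $\gtrsim N^{2\delta-1}$ representations.

Now sum \eqref{eq:B} over the classes $b_0$, and over $O(\log N)$ intervals $[N',e^\tau N']$ covering $[1,N]$. The intervals for which $N'$ is bounded, or $N'/m<(N')^\eta$, contain $O(N^\eta)$ multiples of $m$ in total. In the group case, negative $n$ are handled by replacing $w_0$ with $-w_0$. The theorem follows on taking $\eta$ small in terms of $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
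If $K\ge m^\alpha$, then by \eqref{eq:main} the number of exceptions is
\[
\ll K^{\frac12+(2-2\delta+\eps)(1+1/\alpha)}.
\]
The hypothesis on $\alpha$ makes this exponent less than $1$ for small $\eps$.

For the second claim, fix $\eta$ so small that \eqref{eq:B} with $m=1$ saves a power of $N$. Then $\cS$ contains almost all positive integers in each class modulo $q_0$ that it meets. So every integer in such a class is admissible. In particular, if $m$ is admissible, so is $pm$ for each prime $p\equiv1\pmod{q_0}$. Take $K=Cm^\alpha$ with $C$ a large constant. There are $\gg K/\log K$ such primes up to $K$, which is more than the number of exceptions.
\end{proof}

\begin{thebibliography}{MOW19}

\bibitem[BK10]{BK10} J.~Bourgain and A.~Kontorovich, On representations of integers in thin subgroups of $\SL_2(\Z)$, \emph{Geom. Funct. Anal.} 20 (2010), 1144--1174.

\bibitem[BK14]{BK14} J.~Bourgain and A.~Kontorovich, On Zaremba's conjecture, \emph{Ann. of Math.} 180 (2014), 137--196.

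\bibitem[CHH88]{CHH} M.~Cowling, U.~Haagerup and R.~Howe, Almost $L^2$ matrix coefficients, \emph{J. Reine Angew. Math.} 387 (1988).

\bibitem[DZ16]{DZ} S.~Dyatlov and J.~Zahl, Spectral gaps, additive energy, and a fractal uncertainty principle, \emph{Geom. Funct. Anal.} 26 (2016).

\bibitem[EM93]{EMc} A.~Eskin and C.~McMullen, Mixing, counting, and equidistribution in Lie groups, \emph{Duke Math. J.} 71 (1993).

\bibitem[EM04]{EMa} A.~Eskin and G.~Margulis, Recurrence properties of random walks on finite volume homogeneous manifolds, in \emph{Random Walks and Geometry}, de Gruyter, 2004.

\bibitem[FK14]{FK} D.~A.~Frolenkov and I.~D.~Kan, A strengthening of a theorem of Bourgain--Kontorovich II, \emph{Mosc. J. Comb. Number Theory} 4 (2014).

\bibitem[Gam02]{Ga} A.~Gamburd, On the spectral gap for infinite index ``congruence'' subgroups of $\SL_2(\Z)$, \emph{Israel J. Math.} 127 (2002).

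\bibitem[Hua15]{Hu} S.~Huang, An improvement to Zaremba's conjecture, \emph{Geom. Funct. Anal.} 25 (2015).

\bibitem[Kan21]{Ka} I.~D.~Kan, A strengthening of the Bourgain--Kontorovich method: three new theorems, \emph{Sb. Math.} 212 (2021), 921--964.

\bibitem[MOW19]{MOW} M.~Magee, H.~Oh and D.~Winter, Uniform congruence counting for Schottky semigroups in $\SL_2(\Z)$, \emph{J. Reine Angew. Math.} 753 (2019).

\bibitem[MS19]{MS} N.~G.~Moshchevitin and I.~D.~Shkredov, On a modular form of Zaremba's conjecture, arXiv:1911.07487.

\bibitem[RS25]{RS} J.~Rickards and K.~E.~Stange, Reciprocity obstructions in semigroup orbits in $\SL(2,\Z)$, \emph{Duke Math. J.} 174 (2025), 3197--3244.

\bibitem[SX91]{SX} P.~Sarnak and X.~Xue, Bounds for multiplicities of automorphic representations, \emph{Duke Math. J.} 64 (1991).

\bibitem[Sel65]{Se} A.~Selberg, On the estimation of Fourier coefficients of modular forms, \emph{Proc. Sympos. Pure Math.} 8 (1965), 1--15.

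\bibitem[Shk26]{Sh} I.~D.~Shkredov, On some results of Korobov and Larcher and Zaremba's conjecture, arXiv:2603.14116.

\bibitem[Sul84]{Su} D.~Sullivan, Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups, \emph{Acta Math.} 153 (1984).

\bibitem[Zha16]{Zh16} X.~Zhang, On representation of integers from thin subgroups of $\SL(2,\Z)$ with parabolics, arXiv:1610.00770.

\bibitem[Zha26]{Zh26} X.~Zhang, Expansion in $\SL_2(\Z/q\Z)$ and Zaremba's conjecture, arXiv:2605.02518.

\end{thebibliography}

\end{document}
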